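# Nonuniqueness of streamlines in Gaussian turbulence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the integral curves of a standard synthetic model of turbulence: the stationary, isotropic, divergence-free Gaussian field on $\mathbb R^3$ with von Kármán spectrum and Hölder exponent $H$. For every $H<1/2$, including the Kolmogorov value $H=1/3$, we prove that almost surely more than one integral curve leaves almost every point. Streamlines that start arbitrarily close together are of order $T^{1/(1-2H)}$ apart after a distance $T$, and the continuity equation is almost surely ill posed in the class of bounded densities. The proof shares two features with the analysis of midpoint tau-leaping by Anderson, Ganguly and Kurtz. The length of a leap is a power of the current separation, and the field is evaluated along a predicted path.

## 1. Introduction

This paper concerns particle paths in a rough, time-independent random velocity field. It has two aims. The first is to show that the paths of the usual Gaussian model of turbulence branch, a phenomenon known as spontaneous stochasticity. The second is to find the rate at which the branches separate.

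Our tool has a counterpart in the simulation of chemical reaction networks. Anderson, Ganguly and Kurtz [2] showed that, when the time step is tied to the scale of a system, freezing the coefficients at a predicted state is more accurate than freezing them at the current state. We use a similar gain to identify the generator of the separation of two streamlines, one scale at a time.

### 1.1. The basic model

Fix $0<H<1/2$ and $u_0\in\mathbb R^3$, possibly zero. Let $A_1,A_2,A_3$ be independent, centered, stationary Gaussian fields on $\mathbb R^3$ with spectral density $(1+|k|^2)^{-H-5/2}$, and set
$$b=u_0+\operatorname{curl}A.$$
The field $b$ is divergence free, and locally Hölder continuous of every order below $H$. Its energy spectrum is proportional to $|k|^4(1+|k|^2)^{-H-5/2}$. For $H=1/3$ this is von Kármán's spectrum [13], which has Kolmogorov's $|k|^{-5/3}$ tail.

The streamlines are the solutions of
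$$\frac{dX}{d\tau}=b(X),\qquad X(0)=x.\tag{1.1}$$
They exist by Peano's theorem. We prove three results about them.

1. Two streamlines with vanishing initial distance separate like $T^{1/(1-2H)}$ over a distance $T$ (Theorem 5.1).
2. Almost surely, (1.1) has more than one solution for almost every $x$ (Theorem 5.2).
3. Almost surely, bounded solutions of $\partial_\tau f+\operatorname{div}(bf)=0$ are not determined by their initial data (Theorem 5.3).

### 1.2. Leaping methods

The processes in [2] jump at a rate of order $V$ and are advanced in leaps of length $h=V^{-\beta}$, with $0<\beta<1$. A leap contains many jumps but changes the state little. The Euler method evaluates the intensities at the current state. The midpoint method first moves that state along the drift.

Here is the corresponding heuristic for (1.1). Eddies of size $\ell$ have amplitude $\ell^H$ and gradient $\ell^{H-1}$, and a particle crosses one in a time of order $\ell$. To exploit their randomness, we must evaluate them at a point that is known before the particle reaches them.

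The Euler choice misplaces the particle by $\ell$. The resulting velocity error $\ell^H$ is as large as the eddies themselves. Extrapolation along the current velocity misplaces the particle by only $\ell^{1+H}$, and the error falls to $\ell^{2H}$.

Two particles at distance $r$ will turn out to double their distance in time $r^{1-2H}$, so the velocity that must be resolved is $r^{2H}$. The predictor therefore disposes of all eddies much smaller than $r$. A similar argument disposes of the much larger ones. The remaining eddies are met at rate $V=1/r$, and we compute their effect over one leap of length $h=r^{\beta}$, with $\beta=1-H^2/8$.

### 1.3. Previous analyses

For Gaussian velocities that are white in time (the Kraichnan model), pairs of particles form a diffusion. Branching in that model was found by Bernard, Gawędzki and Kupiainen [4] and analyzed rigorously by Le Jan and Raimond [11].

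This Markov property is lost for correlated or time-independent velocities. Chaves et al. [5] studied such ensembles, largely by scaling arguments. Thomson and Devenish [12] predicted that for $H=1/3$, in the presence of a mean flow, the squared separation grows like the sixth power of time; see also [8].

Specially constructed rough fields with anomalous transport are known; see, for example, [3, 6]. The closest work is that of Colombo, Hess-Childs and Rowan [7]. For autonomous random fields with a multiscale finite range decomposition, they prove well-posedness away from the zeros of the field when the Hölder exponent exceeds $1/2$. Below $1/2$ they give effective regularity estimates and examples of ill-posedness. To our knowledge, nonuniqueness has not been proved for the isotropic Gaussian field at any exponent.

The upper estimates in Section 3 rest on multiscale cancellations, as do the results of [7]. Our contribution is the generator identity of Section 4, the lower bound it yields, and the consequences of that bound. Using the direction of the flow as time goes back to Kesten and Papanicolaou [9], who treated small smooth perturbations of a constant field. The splitting of an integral into conditionally centered terms and a small remainder is also the principle of stochastic sewing [10]. The passage from flows to the continuity equation is Ambrosio's [1].

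### 1.4. Paper outline

Section 2 gives the field a filtration and fixes the scales. Section 3 bounds the strong error of a leap, and Section 4 computes its weak error. Section 5 states and proves the three main theorems. Section 6 contains examples, and the Appendix contains two standard lemmas.

## 2. Representation and scaling of the model

### 2.1. Covariance and filtration

Write $x=(t,y)\in\mathbb R\times\mathbb R^2$. The spatial coordinate $t$ will serve as time.

Each $A_j$ has the Matérn covariance of index $H+1$. By the series for the modified Bessel function, this covariance equals $f_1(|x|^2)+|x|^{2H+2}f_2(|x|^2)$, with $f_1,f_2$ entire and $f_2(0)>0$. Applying $\nabla\nabla^T-I\Delta$ to it gives $R(x)=\operatorname{Cov}(b(x),b(0))$. Hence, for some $c_S>0$,
$$R+S\in C^2(\mathbb R^3),\qquad S(x)=c_S|x|^{2H}\Big((1+H)I-H\frac{xx^T}{|x|^2}\Big).\tag{2.1}$$

The Fourier transform in $y$ of $e^{-|x|}/(4\pi|x|)$ is $e^{-|t|\langle\zeta\rangle}/(2\langle\zeta\rangle)$, where $\langle\zeta\rangle=(1+|\zeta|^2)^{1/2}$. Differentiating in $t$ shows that
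$$P(x)=1_{\{t>0\}}\,t^{H+5/2}(1+|x|)e^{-|x|}|x|^{-3}$$
has Fourier transform in $y$ proportional to $1_{\{t>0\}}t^{H+3/2}e^{-t\langle\zeta\rangle}$. Its full Fourier transform is therefore a multiple of $(\langle\zeta\rangle+ik_1)^{-H-5/2}$, whose squared modulus is $(1+|k|^2)^{-H-5/2}$.

We may thus realize $A$ as a multiple of $P*W$, where $W$ is an $\mathbb R^3$-valued white noise. Then
$$b(t,y)=u_0+\int_{-\infty}^t\int_{\mathbb R^2}K(t-s,y-y')\,W(ds,dy').\tag{2.2}$$
The entries of $K$ are multiples of first derivatives of $P$, so $|\nabla_y^jK(x)|\le C_j|x|^{H-3/2-j}e^{-|x|/4}$. Since $H<1/2$, this gives
$$\|\nabla_y^jK(s,\cdot)\|_{L^2(\mathbb R^2)}\le C_js^{H-1/2-j}e^{-s/4},\qquad j\ge0.\tag{2.3}$$
Let $\mathcal F_t$ be the completed $\sigma$-field generated by $W$ on $(-\infty,t]\times\mathbb R^2$. We write $\mathbb E_t$ for conditional expectation given $\mathcal F_t$.

### 2.2. Redefining the velocity

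For $u=(u_1,u_\perp)\in\mathbb R\times\mathbb R^2$, put
$$\mathcal C=\{u:|u_\perp|<\eta u_1\},\qquad \mathcal U=\mathcal C\cap\{1/M<u_1<M\}.$$
Here $M>1$ is arbitrary, and $\eta>0$, which depends only on $H$, is chosen in Lemma 5.4. Fix $\Gamma\in C_c^\infty(\mathbb R^3;\mathbb R^2)$ with $\Gamma(u)=u_\perp/u_1$ near the closure of $\mathcal U$. While $b\in\mathcal U$, a streamline is the graph of a solution of $\dot y=g(t,y)$, where $g=\Gamma(b)$.

Fix a smooth probability density supported in $\{|x|<1,\ t>0\}$. Let $b^\delta$ be the corresponding mollification of $b$ at scale $\delta$, and let $g^\delta=\Gamma(b^\delta)$. The field $b^\delta$ is smooth, divergence free and adapted. For $|z_0|\le1$ and $0\le t\le1$, define the adapted processes
$$\dot y_i=g^\delta(t,y_i),\qquad y_1(0)=z_0,\quad y_2(0)=0,\qquad z=y_1-y_2.\tag{2.4}$$

### 2.3. Scalings of the separation and the leaps

Let $r$ be a small dyadic number, that is, a power of $2$, and set
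$$\theta=r^{1-2H},\qquad \kappa=H^2/8.$$
Choose dyadic $\ell_0,h,\ell_*$ within a factor $2$ of $r^{1+\kappa}$, $r^{1-\kappa}$ and $\theta^{1+H}$, respectively. For small $r$,
$$r^3<\ell_0<r<h<\ell_*.$$
In Sections 3 and 4 we assume these inequalities, and also $\delta\le r^3$.

A *test function* is a function $\varphi(z)=\varphi_0(z/r)$, where $\varphi_0$ ranges over a bounded subset of $C_c^\infty(\mathbb R^2)$. Such a subset has a common compact support and a uniform bound on each derivative. Constants may depend on this subset and on $H,u_0,\Gamma$. They never depend on $r$, $\delta$, $z_0$, or the times and scales that appear.

## 3. Strong error analysis

### 3.1. Preliminaries

For a random variable $Y$ and a deterministic $a>0$, we write $Y\prec a$, or $Y=O_\prec(a)$, if
$$\|Y\|_{L^n}\le C_{n,\varepsilon}\,r^{-\varepsilon}a\qquad\text{for all }n<\infty,\ \varepsilon>0.$$
Such bounds may be multiplied, integrated, conditioned, and summed over $O(\log(1/r))$ scales. The symbol $O(r^\infty)$ means $O(r^n)$ for every $n$.

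For $\ell>0$, let
$$b_\ell(t,y)=\mathbb E_{t-\ell}\,b(t,y),\qquad g_\ell(t,y)=\mathbb E_{t-\ell}\,g(t,y).$$
By (2.2) and (2.3), $b-b_\ell$ is centered Gaussian, independent of $\mathcal F_{t-\ell}$, with variance $O(\ell^{2H})$. Hence $g_\ell=\Gamma_\ell(b_\ell)$, where $\Gamma_\ell$ is a Gaussian smoothing of $\Gamma$ and
$$\|\Gamma_\ell-\Gamma\|_{C^2}\le C\ell^{2H}.\tag{3.1}$$
Gradients of fields are taken in $y$ from now on.

**Lemma 3.1.** *On a bounded set, the Hölder constant of $b$ of any order below $H$ has all moments. Let $\|\cdot\|$ be the supremum over $y$ in a fixed disc, at a given $t$. For $r^3\le\ell\le1$ and $j=1,2$,*
$$\|b-b_\ell\|+\|g-g_\ell\|\prec\ell^H,\qquad \|\nabla^jb_\ell\|+\|\nabla^jg_\ell\|\prec\ell^{H-j},\qquad \|g^\delta-g\|\prec r^{3H}.$$

*Proof.* The first assertion follows from (2.1) and Kolmogorov's criterion. It implies the bound on $g^\delta-g$.

By (2.3), $\nabla^jb_\ell(t,y)$ is centered Gaussian with variance $O(\ell^{2H-2j})$ for every $j\ge1$. Sobolev's inequality on discs of radius $\ell$ then bounds the $L^n$ norm of $\|\nabla^jb_\ell\|$ by $C_n\ell^{H-j-2/n}$ for $n>2$.

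The maximum of $|b-b_\ell|$ over an $\ell$-net has $L^n$ norm at most $C_n\ell^{H-2/n}$. The preceding bounds control the oscillation between net points. The statements for $g$ follow from (3.1) and the chain rule. $\square$

The paths $y_i$ have bounded speed. Consequently, for $\ell\ge r^3$ and $0\le t-s\le2\ell$, the linear predictor satisfies
$$y_i(t)-y_i(s)-(t-s)\,g(s,y_i(s))\prec\ell^{1+H}.\tag{3.2}$$

For a test function $\varphi$ and a field $G$ on $\mathbb R^2$, define
$$\mathcal D[G](y_1,y_2)=\nabla\varphi(y_1-y_2)\cdot\big(G(y_1)-G(y_2)\big).$$
When the arguments are omitted, they are the true positions at time $t$. Thus $\frac d{dt}\varphi(z(t))=\mathcal D[g^\delta(t)]$, and Lemma 3.1 gives
$$\mathcal D[g^\delta]\prec r^{H-1},\qquad \mathcal D[g_\ell]\prec\ell^{H-1},\qquad \mathcal D[g^\delta-g_{r^3}]\prec r^H\theta^{-1}.\tag{3.3}$$

### 3.2. Bounds on the strong error

The following theorem says that a separation of order $r$ changes little in times much shorter than $\theta$.

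**Theorem 3.2.** *If $\varphi$ is a test function, $s,t\in[0,1]$ and $0<t-s\le\ell_*$, then*
$$\varphi(z(t))-\varphi(z(s))\prec\big((t-s)/\theta\big)^{1/2}.$$

We first estimate the error of a single leap. For dyadic $\ell\ge r^3$ and $2\ell\le t\le1$, put $G_\ell=g_\ell-g_{2\ell}$ and $s=t-2\ell$. Define the predicted positions
$$\hat y_1=y_1(s)+2\ell\, g(s,y_1(s)),\qquad
\hat y_2=\begin{cases}y_2(s)+2\ell\, g(s,y_2(s)),&\ell\le r,\\ \hat y_1-z(s),&\ell>r.\end{cases}$$
Let
$$N_\ell(t)=\mathcal D[G_\ell(t)](\hat y_1,\hat y_2),\qquad Y_\ell(t)=\mathcal D[G_\ell(t)]-N_\ell(t).$$
The predicted positions are $\mathcal F_{t-2\ell}$-measurable, so the tower property gives $\mathbb E_{t-2\ell}N_\ell(t)=0$. By Lemma 3.1, uniformly in the positions and for all $t$,
$$\mathcal D[G_\ell(t)](\cdot,\cdot)\prec\frac{\ell^H}{r\vee\ell}\le(\ell\theta)^{-1/2}.\tag{3.4}$$

**Lemma 3.3.** *If $\ell\le r$, then $Y_\ell(t)\prec\theta^{-1}(\ell/r)^{2H}$. There is a vector $\psi$ of test functions such that, if $\ell>r$,*
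$$|Y_\ell(t)|\le O_\prec(\ell^{2H-1})+O_\prec(\ell^{H-1})\,\big|\psi(z(t))-\psi(z(t-2\ell))\big|.$$

*Proof.* For $\ell\le r$, the Lipschitz constant of $\mathcal D[G_\ell]$ is $O_\prec(r^{-1}\ell^{H-1})$. The first claim follows from (3.2).

For $\ell>r$, regard $\mathcal D[G_\ell]$ as a function of $(y_1,z)$. It vanishes for $z\notin\operatorname{supp}\varphi$ and is $O_\prec(\ell^{H-1})$. Its $y_1$-gradient is $O_\prec(\ell^{H-2})$, and its $z$-gradient is $O_\prec(\ell^{H-1}/r)$. By (3.2), changing $y_1$ to $\hat y_1$ costs $O_\prec(\ell^{2H-1})$.

To handle the change of $z$, take a test function $0\le\chi_0\le1$ equal to $1$ on $\operatorname{supp}\varphi$, and let $\psi(z)=(\chi_0(z),\chi_0(z)z/r)$. It suffices to show that
$$1\wedge\frac{|z-z'|}r\le C|\psi(z)-\psi(z')|\qquad\text{for }z\in\operatorname{supp}\varphi.$$
This is clear if $\chi_0(z')\le1/2$. Otherwise $|z'|\le Cr$, and the inequality follows from $|z-z'|\le|z-\chi_0(z')z'|+(1-\chi_0(z'))|z'|$. $\square$

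*Proof of Theorem 3.2.* Write $L=t-s$. If $L\le r$, the first bound in (3.3) suffices.

Suppose that, for some $\alpha\ge0$, the theorem holds for all test functions with an extra factor $r^{-\alpha}$. By (3.3), this is so for $\alpha=1$. For $r<L\le\ell_*$, let $L'$ be dyadic with $L'\le L<2L'$, and decompose
$$g^\delta=(g^\delta-g_{r^3})+\sum_{r^3\le\ell<L'}G_\ell+g_{L'}.$$
Apply $\mathcal D$ and integrate over $[s,t]$. By (3.3), the first term contributes $O_\prec(L/\theta)$. The last contributes $O_\prec(L^H)$, and $L^H\le(L/\theta)^{1/2}$.

Now consider $G_\ell$. By (3.4), times before $2\ell$ contribute $O_\prec((\ell/\theta)^{1/2})$. At later times the integrand is $N_\ell+Y_\ell$. By (3.4) and Lemma A.1(a), the integral of $N_\ell$ is $O_\prec((L/\theta)^{1/2})$. Lemma 3.3 and the hypothesis, applied to $\psi$, give $Y_\ell\prec r^{-\alpha}\theta^{-1}$. Therefore
$$\varphi(z(t))-\varphi(z(s))\prec(L/\theta)^{1/2}+r^{-\alpha}L/\theta.$$

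Since $(L/\theta)^{1/2}\le C\theta^{H/2}$, we may replace $\alpha$ by $\max\{0,\alpha-H(1-2H)/2\}$. Finitely many repetitions give $\alpha=0$. $\square$

Combining the theorem with Lemma 3.3, we obtain
$$Y_\ell(t)\prec\theta^{-1}\min\big\{(\ell/r)^{2H},\,(r/\ell)^{1/2-H}\big\},\qquad r^3\le\ell<\ell_*.\tag{3.5}$$

## 4. Weak error analysis

By (3.5), only scales close to $r$ contribute to the generator. For $u\in\mathbb R^3$, write $p=\Gamma(u)$ and $B=\nabla\Gamma(u)$, a $2\times3$ matrix, and define
$$D(u,z)=B\int_0^\infty\big[S(a,ap+z)+S(a,ap-z)-2S(a,ap)\big]\,da\;B^T.\tag{4.1}$$
The integrand is $O(\min\{|z|^{2H},|z|^2a^{2H-2}\})$, so the integral converges because $H<1/2$. The function $D$ is continuous, homogeneous of degree $1+2H$ in $z$, and bounded by $C|z|^{1+2H}$. Put
$$\mathcal A_r'=\{r/2\le|z|\le2r\},\qquad \mathcal A_r=\{r/4\le|z|\le4r\}.$$

**Theorem 4.1.** *There is $c>0$, depending only on $H$, with the following property. If $\varphi$ is a test function whose gradient vanishes outside $\mathcal A_r'$, and $\sigma$ is a stopping time with values in $[0,1]$, then*
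$$\begin{aligned}
&\Big|\mathbb E\Big[\varphi(z(\sigma))-\varphi(z_0)-\int_0^\sigma D\big(b(t,y_1(t)),z(t)\big):\nabla^2\varphi(z(t))\,dt\Big]\Big|\\
&\qquad\le Cr^c\Big(1+\theta^{-1}\,\mathbb E\int_0^\sigma1_{\{z(t)\in\mathcal A_r\}}\,dt\Big).
\end{aligned}\tag{4.2}$$

The proof uses the covariance of the noise that arrives during one leap,
$$Q(a,y)=\int_{\ell_0}^h\int_{\mathbb R^2}K(s,y+y')\,K(s-a,y')^T\,dy'\,ds.$$
We prove the next lemma at the end of the section.

**Lemma 4.2.** *For some $c>0$, uniformly in $u$ and in $z\in\mathcal A_r'$,*
$$B\int_0^h\big[2Q(a,ap)-Q(a,ap+z)-Q(a,ap-z)\big]\,da\;B^T=D(u,z)+O(r^{1+2H+c}).$$

*Proof of Theorem 4.1.* Call a quantity *admissible* if it is bounded by the right side of (4.2) for some $c>0$. We use two facts.

(i) Suppose that $Y(t)\prec r^c\theta^{-1}$ and $\mathbb P\{Y(t)\ne0,\ z(t)\notin\mathcal A_r\}=O(r^\infty)$. Then $\mathbb E\int_0^\sigma|Y|\,dt$ is admissible. Indeed, outside an event of probability $O(r^\infty)$ we have $|Y(t)|\le r^{c/2}\theta^{-1}1_{\{z(t)\in\mathcal A_r\}}$. The Cauchy–Schwarz inequality handles the exceptional event.

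(ii) If $|t-s|\le\ell_*$, then $\mathbb P\{z(s)\in\mathcal A_r',\ z(t)\notin\mathcal A_r\}=O(r^\infty)$. To see this, apply Theorem 3.2 to a test function equal to $1$ on $\mathcal A_r'$ and to $0$ outside $\mathcal A_r$.

We must evaluate $\mathbb E\int_0^\sigma\mathcal D[g^\delta(t)]\,dt$. By (3.3), times $t<h$ contribute $O_\prec(hr^{H-1})$, which is admissible. For $t\ge h$, let $L$ be the largest dyadic number not exceeding $t\wedge\ell_*$, and write
$$g^\delta=(g^\delta-g_{r^3})+\sum_{r^3\le\ell<\ell_0}G_\ell+G+\sum_{h\le\ell<L}G_\ell+g_L,\qquad G=g_{\ell_0}-g_h.$$

*Scales far from $r$.* The first term is admissible by (3.3) and (i). So is the last term for $t\ge\ell_*$, because $\ell_*^{H-1}\le C\theta^{H^2-1}$. For $t<\ell_*$ the last term gives $O_\prec(t^{H-1})$, whose integral $O_\prec(\ell_*^H)$ is admissible.

In the two sums, write $\mathcal D[G_\ell]=N_\ell+Y_\ell$. By (3.4) and Lemma A.1(b), the contribution of $N_\ell$ is $O_\prec((\ell/\theta)^{1/2})=O_\prec(\theta^{H/2})$.

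By (3.5), $Y_\ell\prec r^c\theta^{-1}$. Moreover, $Y_\ell$ vanishes unless $z(t)$ or $\hat y_1-\hat y_2$ lies in $\mathcal A_r'$. The second hypothesis of (i) therefore follows from (3.2) when $\ell<\ell_0$, and from (ii) when $\ell\ge h$. Both sums are admissible.

*The leap of length $h$.* It remains to treat $\mathcal D[G(t)]$. Let $s=t-h$ and $u=b(s,y_1(s))$, and let $p$ and $B$ be as in (4.1). We predict both paths with the same slope:
$$\hat y_i(t')=y_i(s)+(t'-s)p,\qquad \hat y_i=\hat y_i(t),\qquad e_i=y_i(t)-\hat y_i.$$
Thus $\hat y_1-\hat y_2=z(s)$.

We may work on the $\mathcal F_s$-measurable event $\{|z(s)|\le4r\}$. Off this event, all terms below that contain derivatives of $\varphi$ at $z(s)$ vanish. By (ii), $\mathcal D[G(t)]$ also vanishes there, except with probability $O(r^\infty)$.

All points involved lie within $Ch$ of $(s,y_1(s))$. Lemma 3.1 gives $y_i(t')-\hat y_i(t')\prec h^{1+H}$ for $s\le t'\le t$. Insert this bound in (2.4), use the Hölder continuity of $b$, and linearize $\Gamma$ at $u$. The result is
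$$e_i=\bar e_i+O_\prec(h^{1+H+H^2}),\qquad \bar e_i=B\int_s^t\big[b(t',\hat y_i(t'))-u\big]\,dt'\prec h^{1+H}.\tag{4.3}$$

At $(t,\hat y_i)$, both $b_{\ell_0}$ and $b_h$ equal $u+O_\prec(h^H)$. With $w=B(b_{\ell_0}-b_h)(t,\cdot)$, (3.1) therefore gives
$$\nabla^jG(t,\hat y_i)=\nabla^jw(\hat y_i)+O_\prec(h^{2H}\ell_0^{-j}),\qquad j=0,1.\tag{4.4}$$

For $j\le2$, the derivatives of order $j$ of $\mathcal D[G](\cdot,\cdot)$ are $O_\prec(r^{-1}h^H\ell_0^{-j})$. Taylor's formula at $(\hat y_1,\hat y_2)$, followed by (4.3) and (4.4), yields
$$\mathcal D[G(t)]=\mathcal D[G(t)](\hat y_1,\hat y_2)+\mathcal Q+Y,\tag{4.5}$$
where
$$\begin{aligned}
\mathcal Q={}&\big(w(\hat y_1)-w(\hat y_2)\big)^T\nabla^2\varphi(z(s))\,(\bar e_1-\bar e_2)\\
&+\nabla\varphi(z(s))\cdot\big(\nabla w(\hat y_1)\bar e_1-\nabla w(\hat y_2)\bar e_2\big).
\end{aligned}$$
The Taylor remainder is $O_\prec(r^{-1}h^{3H}(h/\ell_0)^2)$. The substitutions (4.3) and (4.4) cost $O_\prec(r^{-1}h^{2H+H^2}h/\ell_0)$ and $O_\prec(r^{-1}h^{3H}h/\ell_0)$, respectively. Hence
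$$Y\prec r^{-1}h^{2H+H^2}(h/\ell_0)^2\le C\theta^{-1}r^{H^2-6\kappa}=C\theta^{-1}r^{H^2/4}.$$
By (i) and (ii), the contribution of $Y$ is admissible.

*The conditional mean.* The first term on the right of (4.5) has conditional mean zero given $\mathcal F_s$. The quantities $u$, $p$, $B$ and the predicted paths are $\mathcal F_s$-measurable. The field $(b_{\ell_0}-b_h)(t,\cdot)$ is centered and independent of $\mathcal F_s$, and by (2.2),
$$\mathbb E_s\big[(b_{\ell_0}-b_h)(t,y)\,b(t-a,y')^T\big]=Q(a,y-y'),\qquad 0\le a\le h.$$

Now $\hat y_i-\hat y_i(t-a)=ap$ for both values of $i$. It follows that $\mathbb E_s[\nabla w(\hat y_i)\bar e_i]$ does not depend on $i$, so the second line of $\mathcal Q$ has conditional mean zero. In the cross terms of the first line, the displacements are $ap\pm z(s)$. Lemma 4.2 gives
$$\mathbb E_s\mathcal Q=D(u,z(s)):\nabla^2\varphi(z(s))+O(r^c\theta^{-1})\,1_{\{z(s)\in\mathcal A_r'\}}.\tag{4.6}$$
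The last term is admissible by (i) and (ii).

The centered part $\mathcal D[G(t)](\hat y_1,\hat y_2)+\mathcal Q-\mathbb E_s\mathcal Q$ is $O_\prec(r^{-1}h^H)$. By Lemma A.1(b), it contributes $O_\prec(r^{-1}h^{1+H})$, which is admissible.

Finally, the main term of (4.6) is bounded by $C\theta^{-1}$. Shifting its time argument from $t-h$ to $t$ changes its integral by at most $Ch/\theta\le Cr^{2H-\kappa}$. This proves (4.2). $\square$

*Proof of Lemma 4.2.* If the $s$-integral in $Q$ is extended to $(0,\infty)$, we obtain $R(a,y)$. We estimate the effect of this extension.

The part from $s<\ell_0$ vanishes for $a>\ell_0$, and is $O(\ell_0^{2H})$ by (2.3). It contributes $O(\ell_0^{1+2H})$.

For $a\le h$, the second $y$-derivatives of the part from $s>h$ are bounded by
$$C\int_h^\infty s^{H-5/2}(s-h)^{H-1/2}\,ds=C'h^{2H-2}.$$
This part contributes $O(r^2h^{2H-1})$.

By (2.1), replacing $R$ by $-S$ costs $O(r^2h)$. Extending the $a$-integral to infinity then costs $O(r^2h^{2H-1})$. Each of these errors is $O(r^{1+2H+\kappa(1-2H)})$. $\square$

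## 5. Separation of streamlines

Let $\Delta(T,z_0,\delta)$ be the largest distance, at equal values of $t\in[0,T]$, between the streamlines of $b^\delta$ that start at $0$ and at $(0,z_0)$. Set $\Delta=\infty$ if they do not begin as graphs over $[0,T]$. Limits in $z_0$ are taken through nonzero values.

**Theorem 5.1.** *Let $0<H<1/2$. Then*
$$\lim_{\Lambda\to\infty}\ \limsup_{T\to0}\ \limsup_{z_0\to0}\ \limsup_{\delta\to0}\ \mathbb P\Big\{b(0)\in\mathcal C,\ \frac{\Delta(T,z_0,\delta)}{T^{1/(1-2H)}}\notin[\Lambda^{-1},\Lambda]\Big\}=0.$$

The condition $b(0)\in\mathcal C$ says only that the first coordinate axis points roughly along the flow.

**Theorem 5.2.** *Let $0<H<1/2$. For each $x$, almost surely, (1.1) has two solutions that trace different curves on every interval $[0,\varepsilon]$, where the pair may depend on $\varepsilon$. Consequently, almost surely this holds for Lebesgue almost every $x$.*

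Let $X^\delta(\cdot,x)\in C([0,1];\mathbb R^3)$ be the flow of $b^\delta$. It is globally defined, because stationarity and the Borel–Cantelli lemma show that $b$ grows at most linearly.

**Theorem 5.3.** *Let $0<H<1/2$ and let $\delta_n\to0$ be deterministic. Almost surely, the maps $x\mapsto X^{\delta_n}(\cdot,x)$ do not converge locally in measure. Almost surely, $\partial_\tau f+\operatorname{div}(bf)=0$ has two distinct bounded, nonnegative, compactly supported weak solutions on $[0,1]\times\mathbb R^3$ with the same initial value.*

The proofs apply Theorem 4.1 to the functions
$$\Phi_\mu(z)=\frac{q}{\mu+q},\qquad q=|z|^{1-2H},\quad \mu>0.$$
We also regard $\Phi_\mu$ as a function of $\rho=|z|$, and put $m(\rho)=\mu q/(\mu+q)^2\le1$. Then
$$\rho\Phi_\mu'=(1-2H)m,\qquad \rho^2\Phi_\mu''=\Big((1-2H)\frac{\mu-q}{\mu+q}-1\Big)\rho\Phi_\mu'.\tag{5.1}$$
Further differentiation gives $|\rho^j\Phi_\mu^{(j)}|\le C_jm$ for $j\ge1$. Also $m(\rho)/m(r)$ is bounded above and below for $r/4\le\rho\le4r$. These bounds are uniform in $\mu$.

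**Lemma 5.4.** *There is $\eta>0$, depending only on $H$, such that for $u\in\mathcal U$, $z\ne0$ and $\mu>0$,*
$$\frac{c_1\mu}{(\mu+q)^2}\le D(u,z):\nabla^2\Phi_\mu(z)\le\frac{C_1\mu}{(\mu+q)^2}.$$
*The positive constants $c_1,C_1$ depend only on $H$ and $M$.*

*Proof.* Let $D_\parallel$ and $D_\perp$ be the diagonal entries of $D(u,z/|z|)$ in the directions parallel and perpendicular to $z$. By homogeneity,
$$D(u,z):\nabla^2\Phi_\mu=q^{-1}\big(D_\parallel\,\rho^2\Phi_\mu''+D_\perp\,\rho\Phi_\mu'\big).$$
The upper bound follows from (5.1). For the lower bound, it suffices that $D_\parallel\ge0$ and that $D_\perp-(2-2H)D_\parallel$ be bounded away from zero.

On $\mathcal U$ we have $B=u_1^{-1}(-p\mid I)$. Thus $u_1^2D(u,z/|z|)$ is a continuous function of $p$ and $z/|z|$ alone, and it is enough to verify strict inequalities at $p=0$. Put
$$I_1=\int_{\mathbb R}\big[(a^2+1)^H-|a|^{2H}\big]\,da>0,\qquad I_2=\int_{\mathbb R}(a^2+1)^{H-1}\,da.$$
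Differentiating $\int_{\mathbb R}[(a^2+\rho^2)^H-|a|^{2H}]\,da=\rho^{1+2H}I_1$ at $\rho=1$ gives $2HI_2=(1+2H)I_1$. At $p=0$, (2.1) and (4.1) therefore give
$$u_1^2D_\perp=c_S(1+H)I_1,\qquad u_1^2D_\parallel=c_S\big((1+H)I_1-HI_2\big)=\tfrac12c_SI_1.$$
Hence $D_\perp-(2-2H)D_\parallel=4HD_\parallel>0$. $\square$

Let $C_0=1+\sup|\Gamma|$, and define
$$\sigma_T=T\wedge\inf\{t\ge0:\ b(t,y)\notin\mathcal U\text{ for some }|y|\le C_0T\},\qquad Z_T=\sup_{t\le T}|z(t)|^{1-2H}.$$
The stopping time $\sigma_T$ depends only on $b$. If $|z_0|\le T$, then $|y_i(t)|\le C_0T$ for $t\le T$. By continuity, $b(0)\in\mathcal U$ implies that $\sigma_T=T$ for all small $T$.

**Lemma 5.5.** *There are $T_0,c,C>0$ such that, for $T\le T_0$, $0<|z_0|\le T$ and $\lambda>0$,*
$$\limsup_{\delta\to0}\mathbb P\{\sigma_T=T,\ Z_T\le\lambda T\}\le C(\lambda+T^c),\tag{5.2}$$
$$\limsup_{\delta\to0}\mathbb P\{\sigma_T=T,\ Z_T\ge\lambda T\}\le C(\lambda^{-1}+T^c)+\frac{2|z_0|^{1-2H}}{\lambda T}.\tag{5.3}$$

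*Proof.* Take any sequence $\delta\to0$ and stopping times $\sigma^\delta\le\sigma_T$. The paths $y_i$ are uniformly Lipschitz. Along a subsequence, $(b,\sigma_T,\sigma^\delta,y_1,y_2)$ therefore converges in law. Denote the limit by $(b,\sigma_T,\sigma,y_1,y_2)$.

The functional on the left of (4.2) is bounded and continuous. The occupation time of the closed set $\mathcal A_r$ is upper semicontinuous. Hence the limit satisfies (4.2) for *every* small dyadic $r$.

Choose a smooth $\chi\ge0$, supported in $[1/2,2]$, with $\sum_r\chi(\rho/r)=1$ for $\rho>0$. Set
$$\varphi_r(z)=-\frac1{m(r)}\int_{|z|}^\infty\chi(\rho/r)\,\Phi_\mu'(\rho)\,d\rho.$$
These are test functions of the kind required in Theorem 4.1, uniformly in $r$ and $\mu$. For every $z$, including $z=0$,
$$\sum_rm(r)\big(\varphi_r(z)-\varphi_r(z_0)\big)=\Phi_\mu(z)-\Phi_\mu(z_0).$$

Multiply (4.2) by $m(r)$ and sum over $r\le4C_0T$; larger $r$ contribute nothing on the left. The sums converge absolutely, since $m(r)/r^{1-2H}\le1/\mu$ and the annuli have bounded overlap. The total error is at most $CT^c(1+J)$, where
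$$J=\mathbb E\int_0^\sigma\frac{\mu}{(\mu+q(t))^2}\,1_{\{z(t)\ne0\}}\,dt\le\frac T\mu,\qquad q(t)=|z(t)|^{1-2H}.$$
For $T_0$ small, Lemma 5.4 now gives, uniformly in $\mu$,
$$\tfrac12c_1J-CT^c\le\mathbb E\,\Phi_\mu(z(\sigma))-\Phi_\mu(z_0)\le2C_1J+CT^c.\tag{5.4}$$

First take $\sigma=\sigma_T\wedge t$; a single subsequence serves for all $t$. Letting $\mu\to0$ in the left inequality of (5.4) shows that
$$\mathbb P\{z(\sigma_T\wedge t)=0\}\le CT^c.$$
Next take $\sigma=\sigma_T$ and $\mu=\lambda T$. Then $J\le C$ by (5.4), and the integrand of $J$ is at least $1/(4\mu)$ when $0<q(t)\le\mu$. Together, these two bounds give
$$\mathbb E\int_0^{\sigma_T}1_{\{q(t)\le\lambda T\}}\,dt\le C(\lambda+T^c)T.$$
On the closed event $\{\sigma_T=T,\ Z_T\le\lambda T\}$, the integral equals $T$. The portmanteau theorem gives (5.2).

For (5.3), again take $\mu=\lambda T$, and let $\sigma^\delta=\sigma_T\wedge\inf\{t:q(t)\ge\mu\}$. On the event in (5.3) we have $\Phi_\mu(z(\sigma^\delta))\ge1/2$. The right inequality of (5.4) completes the proof. $\square$

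*Proof of Theorem 5.1.* On $\{\sigma_T=T\}$, for $|z_0|\le T$ and all small $\delta$, the graphs of $y_1$ and $y_2$ are streamlines of $b^\delta$. Then $\Delta^{1-2H}=Z_T$.

Apply (5.2) with $\lambda=\Lambda^{-(1-2H)}$ and (5.3) with $\lambda=\Lambda^{1-2H}$. Since $\mathbb P\{b(0)\in\mathcal U,\ \sigma_T<T\}\to0$ as $T\to0$, this proves the statement with $\mathcal U$ in place of $\mathcal C$. Now let $M\to\infty$. $\square$

*Proof of Theorem 5.2.* By stationarity, take $x=0$. Let $E_T$ be the event that $\dot y=g(t,y)$, $y(0)=0$, has only one solution on $[0,T]$. Solutions can be continued, so $E_T$ increases as $T$ decreases.

On $E_T$, the Arzelà–Ascoli theorem shows that $Z_T\to0$ as $(z_0,\delta)\to(0,0)$. Fatou's lemma and (5.2), with $\lambda\to0$, give
$$\mathbb P(E_T\cap\{\sigma_T=T\})\le CT^c.$$
Letting $T\to0$, we find that $\bigcup_TE_T$ meets $\{b(0)\in\mathcal U\}$ in a null set.

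Near the origin $b_1>0$ on the latter event. The graph of each solution $y$ thus becomes a solution of (1.1) under the time change $dt/d\tau=b_1(t,y(t))$. Letting $M\to\infty$ proves the assertion on $\{b(0)\in\mathcal C\}$.

The law of $\operatorname{curl}A$ is invariant under rotations, and $u_0$ was arbitrary. The assertion therefore holds on every rotated cone. Finitely many such cones cover $\mathbb R^3\setminus\{0\}$, and $b(0)\ne0$ almost surely. Fubini's theorem gives the statement for almost every $x$. $\square$

*Proof of Theorem 5.3.* Let $\Omega_0$ be the event that the maps converge locally in measure. Fix a ball $\mathcal B$ and $T\le T_0\wedge(2M)^{-1}$. Write $\sigma_T^x$ and $Z_T^x$ for the quantities built from $b(x+\cdot)$, with $\delta=\delta_n$.

Translation is continuous for convergence in measure. Hence, on $\Omega_0$, for every $\varepsilon>0$,
$$\lim_{z_0\to0}\limsup_{n\to\infty}\Big|\Big\{x\in\mathcal B:\ \big\|X^{\delta_n}(\cdot,x+(0,z_0))-X^{\delta_n}(\cdot,x)\big\|_\infty>\varepsilon\Big\}\Big|=0.$$

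Suppose that $\sigma_T^x=T$ and that $n$ is large, uniformly in $x\in\mathcal B$. The two trajectories then begin as graphs of bounded slope over an interval of length $T$, which they cross within time $2MT\le1$. If the trajectories stay within $\varepsilon$ of each other, the graphs stay within $C\varepsilon$. For small $\varepsilon$ this forces $Z_T^x\le\lambda T$. Fatou's lemma, stationarity and (5.2) give
$$\mathbb E\big[1_{\Omega_0}\,|\{x\in\mathcal B:\sigma_T^x=T\}|\big]\le C(\lambda+T^c)|\mathcal B|.$$

Let $\lambda,T\to0$, and then let $\mathcal B$ increase to $\mathbb R^3$. Almost surely on $\Omega_0$, the open set $\{x:b(x)\in\mathcal U\}$ has measure zero and is therefore empty. But $b$ is ergodic, being Gaussian with a spectral density, and $\mathbb P\{b(0)\in\mathcal U\}>0$. This set is thus almost surely nonempty, and $\mathbb P(\Omega_0)=0$.

The second assertion follows from Lemma A.2. $\square$

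*Remark.* We have not treated the critical exponent $H=1/2$, at which the integral (4.1) diverges. Nor have we considered regularization by molecular diffusion, or identified a limiting law for the streamlines.

## 6. Examples

**Example 6.1.** Take the Kolmogorov exponent $H=1/3$. A separation $r$ evolves over distances of order $\theta=r^{1/3}$. By Theorem 5.1, the squared separation after a distance $T$ is of order $T^6$ in probability. This is the exponent predicted in [12], in place of Richardson's $T^3$. The theorem describes typical pairs. It makes no claim about the mean square separation, which is also affected by rare points where $b$ is small.

**Example 6.2.** The third dimension is needed. In the plane, a continuous divergence-free field is $\nabla^\perp A$ for a $C^1$ function $A$. Near a point where the field does not vanish, every solution lies on a regular level curve of $A$ and is unique, whatever the Hölder exponent. In our proof the extra dimension appears as the term $D_\perp$ in Lemma 5.4.

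## Appendix

**Lemma A.1.** *Let $I\subset[0,1]$ be an interval and $n\ge2$. Let $N$ be a measurable adapted process on $I$ with $\mathbb E_{t-\ell}N(t)=0$ and $\|N(t)\|_{L^n}\le a$. Then:*

*(a) $\big\|\int_IN(t)\,dt\big\|_{L^n}\le C_n\,a\,(\ell|I|)^{1/2}$.*

*(b) For every stopping time $\sigma$, $\big|\mathbb E\int_I1_{\{t<\sigma\}}N(t)\,dt\big|\le a\,\ell^{1-1/n}$.*

*Proof.* Part (a) is immediate if $|I|\le\ell$. Otherwise, extend $N$ by zero and write the integral as $\int_0^\ell\sum_jN(s+j\ell)\,ds$. For each $s$, the sum has at most $1+|I|/\ell$ nonzero terms, and they are martingale differences. Burkholder's and Minkowski's inequalities give the bound.

For (b), the expectation vanishes if $1_{\{t<\sigma\}}$ is replaced by the $\mathcal F_{t-\ell}$-measurable variable $1_{\{t-\ell<\sigma\}}$. The two indicators differ on a time interval of length $\ell$, so Hölder's inequality gives the bound. $\square$

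The next lemma is a form of Ambrosio's argument [1].

**Lemma A.2.** *Fix a continuous divergence-free field $b$ of at most linear growth. Suppose that bounded, nonnegative, compactly supported solutions of the continuity equation on $[0,1]$ are determined by their initial values. Then $X^{\delta_n}$ converges locally in measure.*

*Proof.* Let $x$ be uniform on a ball $\mathcal B$. The laws of $X^{\delta_n}(\cdot,x)$ are tight. Every limit point is carried by integral curves of $b$ that stay in a fixed compact set. Because the flows preserve volume, its time marginals have densities at most $1/|\mathcal B|$.

Let $\pi$ be the average of two limit points, and let $\pi_x$ be its conditional law given the starting point. Suppose that $\pi_x$ is not a point mass for almost every $x$. Then there are a rational time $\tau$, disjoint balls $E_1,E_2$, an integer $k$ and a set $\mathcal B'\subset\mathcal B$ of positive measure such that
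$$\pi_x\{X(\tau)\in E_i\}\ge1/k,\qquad x\in\mathcal B',\ i=1,2.$$
Condition $\pi_x$ on each of these events and integrate over $\mathcal B'$. The time marginals are two weakly continuous solutions, bounded by $k$, with initial value $1_{\mathcal B'}$. They differ at time $\tau$, contrary to the hypothesis.

All limit points are therefore induced by one map $x\mapsto X(\cdot,x)$. Weak convergence to a law carried by the graph of a map, with the law of $x$ fixed, implies convergence in measure to that map. $\square$
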